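\documentclass[10pt]{amsart}

\usepackage{mathtools, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\title[Elementary equivalence and nuclearity]{Nuclearity is an elementary invariant of exact $C^*$-algebras and of simple tracial $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
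We prove that a unital $C^*$-algebra which is elementarily equivalent to a nuclear $C^*$-algebra is itself nuclear, provided that it is exact, or that it is simple and has a trace. Exactness is also an elementary invariant of simple tracial $C^*$-algebras. As applications, $\mathcal O_2$ is the only separable exact model of its theory, and a separable simple model of the theory of the Jiang--Su algebra $\mathcal Z$ is either isomorphic to $\mathcal Z$ or a nuclear counterexample to the universal coefficient theorem.
\end{abstract}

\maketitle

\section{Introduction}

Two $C^*$-algebras are \emph{elementarily equivalent} if they have the same first-order theory or, equivalently, isomorphic ultrapowers. A basic problem in the model theory of operator algebras is to decide which structure is remembered by the theory. Kunnawalkam Elayavalli and Schafhauser (\cite{KES}) showed that the theory of $C^*_r(F_n)$ remembers $n$, by computing the $K_1$-group of ultraproducts of simple $C^*$-algebras with unique trace and strict comparison. Later work indicates that $K$-theory is essential in that result: the free group factors are isomorphic (\cite{OpenAI}), so are the $C^*$-algebras of free semicircular systems (\cite{Shlyakhtenko}), and many reduced free products are classified by $K$-theoretic data (\cite{ELN}). One then wants to know whether the theory also detects analytic properties, and above all whether it detects nuclearity.

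In general it does not, since an ultrapower of an infinite-dimensional simple $C^*$-algebra is not even exact. For this reason, nuclearity has been treated as an omitting types property rather than a first-order one (\cite[Section~5]{FHLRTVW}). However, the non-nuclear algebras of greatest interest, such as reduced group $C^*$-algebras, are usually exact or simple with a trace. We show that in both of these classes the theory does determine nuclearity.

\begin{theorem}\label{thm:nuclear}
Let $A$ and $B$ be elementarily equivalent unital $C^*$-algebras, and suppose that $A$ is nuclear. If $B$ is exact, or if $B$ is simple and has a trace, then $B$ is nuclear.
\end{theorem}

Nothing further is assumed about $A$. In fact, $A$ may be an ultraproduct of nuclear $C^*$-algebras, so within either class, nuclearity is axiomatized by the sentences that hold in all nuclear $C^*$-algebras. Neither simplicity nor the existence of a trace suffices alone, as the ultrapowers of $\mathcal O_2$ and $\mathcal Z$ show.

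Earlier work exhibited particular $C^*$-algebras that are not elementarily equivalent to nuclear ones. Examples obtained from tracial obstructions appear in \cite[Section~7]{FHLRTVW}, and Farah and Szab\'o proved that the Calkin algebra is another (\cite{FarahSzabo}). The closest general result known to us is the theorem of Goldbring and Sinclair that an exact, existentially closed $C^*$-algebra is nuclear (\cite{GoldbringSinclair}). Theorem~\ref{thm:nuclear} says that \emph{every} exact, non-nuclear, unital $C^*$-algebra is an example. This includes traceless algebras such as $C^*_r(F_2) \otimes \mathcal O_2$. Combining the theorem with classification results, and with the main technical result of \cite{KES}, gives the following rigidity statements.

\begin{corollary}\label{cor:models}
Let $B$ be a separable $C^*$-algebra.
\begin{enumerate}
\item If $B$ is exact and elementarily equivalent to $\mathcal O_2$, then $B \cong \mathcal O_2$.
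\item If $B$ is simple and elementarily equivalent to $\mathcal Z$, then $B$ is nuclear. If $B$ also satisfies the universal coefficient theorem, then $B \cong \mathcal Z$.
\end{enumerate}
\end{corollary}

We have not been able to remove the last hypothesis in (2).

A $C^*$-algebra is nuclear precisely when it is exact and has Lance's weak expectation property (WEP). We treat these two properties separately, and Theorem~\ref{thm:nuclear} follows from the next two results.

\begin{theorem}\label{thm:wep}
Let $B$ be elementarily equivalent to an ultraproduct of unital $C^*$-algebras with the WEP. If $B$ is exact or has a faithful trace, then $B$ has the WEP.
\end{theorem}

\begin{theorem}\label{thm:exact}
Let $B$ be elementarily equivalent to an ultraproduct of unital exact $C^*$-algebras. If $B$ is simple and has a trace, then $B$ is exact.
\end{theorem}

These also give information on the $C^*$-algebraic Tarski problem for arbitrary groups.

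\begin{corollary}\label{cor:groups}
Let $G$ and $H$ be discrete groups such that $C^*_r(G)$ and $C^*_r(H)$ are elementarily equivalent. Then $G$ is amenable if and only if $H$ is. If $G$ is exact and $H$ is $C^*$-simple, then $H$ is exact. If $G$ is a non-abelian free group, then $H$ is $C^*$-simple and exact.
\end{corollary}

Let us describe the method. The WEP asks that certain minimal and maximal tensor norms agree. The maximal norms in question are given by a factorization formula, which is visibly first-order. The minimal norms are suprema over finite rank operators in irreducible representations. Along an ultraproduct these ranks tend to infinity, and there is no evident reason for an isomorphism of ultraproducts to respect such witnesses.

To transport a witness, we attach to it a \emph{tower}. This is a system of algebraic relations, modelled on a sequence of representations of $\Gamma = \mathbb Z^3 \rtimes SL_3(\mathbb Z)$ in which each is induced from the previous one. The bottom of the tower has dimension $7$, and its top has dimension comparable to the rank of the witness. In any other presentation of the ultraproduct, we start with a finite rank vector at the bottom and climb one level at a time. Property (T) removes the error made at each step, so errors do not accumulate. Exactness, or a faithful trace, makes it impossible to climb forever. We therefore arrive at the top with a finite rank vector, and this vector recovers the witness.

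The use of property (T) and finite-dimensional representations to obstruct exactness goes back to Wassermann (\cite{Wassermann}); see also \cite{JungePisier}. Property (T) has been applied to coronas and their theories in \cite{Farah, FarahSzabo}, and to the theories of II$_1$ factors in \cite{Peterson}. Self-embeddings of Kazhdan groups have also appeared in recent work on obstructions to finite-dimensional approximation of groups, although we use no result from that work.

\section{Preliminaries}

Apart from cones and hereditary subalgebras, $C^*$-algebras are unital. A \emph{trace} on a $C^*$-algebra is a tracial state. We write $\Tr$ for the usual trace on operators, $\tr$ for the normalized trace on matrices, and $\HS(H', H)$ for the Hilbert--Schmidt operators from $H'$ to $H$, with norm $\|\cdot\|_2$. The \emph{centralizer} of a state $\phi$ on $C$ is the $C^*$-algebra of all $y \in C$ with $\phi(yz) = \phi(zy)$ for every $z \in C$.

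Section~\ref{sec:ultra} fixes notation for ultraproducts. Sections~\ref{sec:excision} and~\ref{sec:norms} collect facts about excision and tensor norms, and Section~\ref{sec:group} introduces the representations from which towers are built.

\subsection{Ultraproducts}\label{sec:ultra}

Suppose $B$ is elementarily equivalent to an ultraproduct of members of some class of $C^*$-algebras. By the Keisler--Shelah theorem (\cite[Theorem~5.7]{BBHU}), some ultrapower of $B$ is isomorphic to an ultraproduct of members of that class. We will therefore work with a $C^*$-algebra having two presentations
\begin{equation}\label{eq:two}
	C = \prod_\U A_i = \prod_\V B_j.
\end{equation}
After taking a further ultrapower, we may assume both ultrafilters are countably incomplete. Fix positive numbers $\epsilon_i$ and $\epsilon_j$ tending to $0$ along $\U$ and $\V$, respectively.

An element of $C$ has representing families on both sides of \eqref{eq:two}. We represent contractions, positive contractions, and unitaries by elements of the same kind, and we usually omit the index. Thus $\lim_\U F(x)$ means that $F$ is evaluated on representatives of $x$ in the $A_i$, and $\lim_\V F(x)$ means that it is evaluated on representatives in the $B_j$.

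A state $\phi$ on $C$ is \emph{$\V$-spatial} if there are irreducible representations of the $B_j$ on Hilbert spaces $H_j$ and finite rank density operators $\rho_j$ on $H_j$ such that $\phi(x) = \lim_\V \Tr(\rho_j x)$ for $x \in C$.

\begin{lemma}\label{lem:ps}
If $\phi$ is $\V$-spatial and $y$ is in its centralizer, then $\lim_\V \|[\rho_j^{1/2}, y]\|_2 = 0$.
\end{lemma}

\begin{proof}
By linearity, we may assume $y$ is unitary. By Kaplansky's density theorem, there are contractions $z_j \in B_j$ with $\|y^*\rho_j y - \rho_j\|_1 \leq |\Tr(\rho_j (y z_j y^* - z_j))| + \epsilon_j$. The right side tends to $|\phi(yzy^* - z)| = 0$, where $z = (z_j)$. Now apply the Powers--St{\o}rmer inequality.
\end{proof}

\subsection{Excision}\label{sec:excision}

We will use Glimm's lemma in the following form (see \cite[Proposition~4.10]{KirchbergRordam}): if a $C^*$-algebra $E$ has an irreducible representation of dimension at least $m$, then there is a $^*$-homomorphism $\Lambda \colon C_0((0,1]) \otimes M_m \to E$ with $\|\Lambda(\id \otimes 1)\| = 1$. The next lemma places a given finite-dimensional compression inside the algebra.

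\begin{lemma}\label{lem:excision}
Let $\pi \colon A \to B(H)$ be irreducible, let $V \colon \mathbb C^d \to H$ be linear, let $F \subseteq A$ be finite, and let $\epsilon > 0$. There are a positive $e \in A$ of norm one and a row $R \in M_{1,d}(A)$ such that
\begin{equation}\label{eq:excision}
	\big\| y^* \big( R^* a R - V^*\pi(a)V \otimes 1_A \big) z \big\| \leq \epsilon, \qquad a \in F,
\end{equation}
whenever $y$ and $z$ are contractive matrices with $d$ rows and entries in $\overline{eA}$.
\end{lemma}

\begin{proof}
Fix a unit vector $\eta \in H$ with associated pure state $\omega$. Kadison's transitivity theorem gives $R_1, \ldots, R_d \in A$ with $\pi(R_x)\eta = V\delta_x$. Then $\omega$ vanishes on the entries of $G_a = R^*aR - V^*\pi(a)V \otimes 1_A$. Pure states can be excised (\cite{AAP}), so there is a positive $e_0 \in A$ of norm one with $\|(1 \otimes e_0) G_a (1 \otimes e_0)\| \leq \epsilon/4$ for $a \in F$. Put $e = (2e_0 - 1)_+$. By functional calculus, each $y$ as in the statement has the form $(1 \otimes e_0) y'$ with $\|y'\| \leq 2$, and \eqref{eq:excision} follows.
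\end{proof}

If $1 \in F$ and $V$ is a contraction, then \eqref{eq:excision} gives $\|Ry\|^2 \leq 1 + \epsilon$. This will ensure that the families constructed from $R$ are bounded.

\subsection{Tensor norms}\label{sec:norms}

For a tuple $a = (a_1, \ldots, a_k)$ in $A$, let $\|a\|_{\min}$ and $\|a\|_{\max}$ be the minimal and maximal tensor norms of $\sum_r a_r \otimes U_r$, where the $U_r$ are the canonical generators of the full group $C^*$-algebra $C^*(F_k)$. We need four standard facts.
\begin{itemize}
\item[(F1)] $\|a\|_{\max}$ is the infimum of $\|\sum_r x_r x_r^*\|^{1/2} \|\sum_r y_r^* y_r\|^{1/2}$ over all factorizations $a_r = x_r y_r$ in $A$ (\cite{Haagerup}; see \cite[Chapter~6]{Pisier}).
\item[(F2)] $A$ has the WEP if and only if $\|a\|_{\min} = \|a\|_{\max}$ for all tuples in all matrix algebras over $A$ (\cite{Kirchberg, Pisier96}; see \cite[Chapter~9]{Pisier}).
\item[(F3)] $A$ is exact if and only if, for every finite-dimensional subspace $F \subseteq A$ and $\epsilon > 0$, there is a unital completely positive (u.c.p.) map $\Phi \colon A \to M_d$ with $\|Y\| \leq (1 + \epsilon) \|(\Phi \otimes \id)(Y)\|$ for all $m$ and all $Y \in F \otimes M_m$ (see \cite[Chapter~10]{Pisier} and \cite[Section~3.9]{BrownOzawa}). The same inequality then holds with any $B(K)$ in place of $M_m$.
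\item[(F4)] $A$ is nuclear if and only if it is exact and has the WEP (see \cite{BrownOzawa}).
\end{itemize}

For $k$-tuples $a$ in $B(H)$ and $b$ in $B(H')$, and $\xi \in \HS(H', H)$, put
\begin{equation}
	\beta(a, b; \xi) = \re \sum_{r=1}^k \Tr(\xi^* a_r \xi b_r).
\end{equation}
This is the quadratic form of $\re \sum_r a_r \otimes b_r^{\rm op}$ on $\HS(H', H) = H \otimes \overline{H'}$, where $b_r^{\rm op}$ acts by right multiplication. For $k$-tuples $a$ and $b$ in a $C^*$-algebra $A$, define
\begin{equation}
	\nu(a, b) = \sup \big\{ \beta(\pi(a), \pi(b); \xi) : \pi \text{ irreducible},\ \xi \in \HS(H_\pi, H_\pi),\ \|\xi\|_2 = 1 \big\}.
\end{equation}
Define $\nu_d(a,b)$ in the same way, using only $\xi$ of rank at most $d$. These functions are Lipschitz on bounded sets, uniformly in $A$ and $d$, so their ultralimits do not depend on representatives. Also, $\nu$ is unchanged when $a$ and $b$ are embedded diagonally in $M_m(A)$.

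\begin{lemma}\label{lem:min}
For a $k$-tuple $a$ in $A$, let $\tilde a_r = a_r \otimes e_{12} \in M_2(A)$. Then $\|a\|_{\min} = 2 \sup_b \nu(\tilde a, b)$, where $b$ ranges over the $k$-tuples of contractions in $M_2(A)$.
\end{lemma}

\begin{proof}
Contractions have unitary dilations, so $\|a\|_{\min}$ is the supremum of $\|\sum_r \pi(a_r) \otimes m_r\|$ over irreducible representations $\pi$ of $A$ and contractions $m_r$ on Hilbert spaces. Fix $\pi$, acting on $H$, and suppress it. If $\xi \in \HS(H^2, H^2)$ has components $\xi_1, \xi_2 \in \HS(H^2, H)$, then
\[
	\beta(\tilde a, b; \xi) = \re \sum_r \Tr(\xi_1^* a_r \xi_2 b_r) \leq \|a\|_{\min} \|\xi_1\|_2 \|\xi_2\|_2 \leq \tfrac12 \|a\|_{\min} \|\xi\|_2^2.
\]
Conversely, let $m_r \in B(K)$ be contractions and let $\eta_1, \eta_2 \in \HS(K, H)$ be finite rank unit vectors. Choose partial isometries $J_s \colon K \to H^2$ with $\eta_s J_s^* J_s = \eta_s$, and put $\xi_s = 2^{-1/2} \eta_s J_s^*$. By Kaplansky's density theorem, there are contractions $b_r \in M_2(A)$ weakly close to $J_2 m_r J_1^*$. Then $\beta(\tilde a, b; \xi)$ is as close as we like to $\frac12 \re \sum_r \Tr(\eta_1^* a_r \eta_2 m_r)$.
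\end{proof}

The next lemma lets us assume that the non-zero singular values of a witness are comparable.

\begin{lemma}\label{lem:flat}
Given $k$ and $\epsilon > 0$, there is $\theta > 0$ with the following property. If $a$ and $b$ are $k$-tuples of contractions on $H$ and $H'$, and $\xi \in \HS(H', H)$ is a finite rank unit vector, then there is a non-zero $\xi'$ with $\rank \xi' \leq \rank \xi$, with all non-zero singular values in $[\theta, 1]$, and with
\[
	\beta(a, b; \xi') \geq (\beta(a, b; \xi) - \epsilon) \|\xi'\|_2^2.
\]
\end{lemma}

\begin{proof}
Write $\xi = \sum_{s \geq 0} \xi_s$, where $\xi_s$ is the part of the singular value decomposition with values in $(2^{-s-1}, 2^{-s}]$. Let $T\eta = \sum_r a_r \eta b_r$. For $s < t$, both $|\langle T\xi_s, \xi_t \rangle|$ and $|\langle T\xi_t, \xi_s \rangle|$ are at most $k \|\xi_s\|_1 \|\xi_t\| \leq 2k \, 2^{s-t} \|\xi_s\|_2^2$. Hence
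\[
	\sum_{s, t} |s - t| \, |\langle T\xi_s, \xi_t \rangle| \leq 8k.
\]
Fix an integer $L \geq 8k/\epsilon$. There are $L$ partitions of $\mathbb Z$ into intervals of length $L$, and at most $|s - t|$ of them separate $s$ from $t$. So for one of these partitions, the vectors $\xi_I = \sum_{s \in I} \xi_s$ satisfy $\sum_I \beta(a, b; \xi_I) \geq \beta(a, b; \xi) - \epsilon$. Since $\sum_I \|\xi_I\|_2^2 = 1$, a multiple of some $\xi_I$ works, with $\theta = 2^{-L}$.
\end{proof}

Exactness amounts to a uniform bound on the ranks of witnesses.

\begin{lemma}\label{lem:rank}
\leavevmode
\begin{enumerate}
\item Let $A$ be exact, let $a$ be a $k$-tuple of contractions in $A$, and let $\epsilon > 0$. There is $d$ such that for every $k$-tuple $b$ of contractions in $A$, there are irreducible representations $\pi, \pi'$ of $A$ and a unit vector $\xi \in \HS(H_{\pi'}, H_\pi)$ of rank at most $d$ with $\beta(\pi(a), \pi'(b); \xi) \geq \nu(a, b) - \epsilon$.
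\item Let $B$ be simple and not exact. There are a tuple $a$ of contractions in $B$ and $\delta > 0$ such that for every $d$, some tuple $b$ of contractions in $B$ satisfies $\nu(a, b) \geq \nu_d(a, b) + \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $\Phi \colon A \to M_d$ from (F3) for the span of $1$, the $a_r$, and the $a_r^*$, with tolerance $\epsilon/(6k)$. Given $b$, choose an irreducible $\pi'$ such that the positive element $Y = k + \re \sum_r a_r \otimes \pi'(b_r)^{\rm op}$ has norm greater than $k + \nu(a,b) - \epsilon/3$. As $\|Y\| \leq 2k$, we get $\|(\Phi \otimes \id)(Y)\| > k + \nu(a,b) - \epsilon$. Every vector of $\mathbb C^d \otimes \overline{H_{\pi'}}$ lies in $\mathbb C^d \otimes \overline K$ for some subspace $K$ of dimension at most $d$. So for some such $K$, the compression of $Y$ to $A \otimes B(\overline K)$ has norm greater than $k + \nu(a,b) - \epsilon$. This norm is attained at a pure state, which is given by a unit vector $\xi \in H_\pi \otimes \overline K$ for some irreducible $\pi$.

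(2) Note that $B$ is infinite-dimensional. Suppose the conclusion fails. Fix linearly independent self-adjoint contractions $a_1, \ldots, a_k \in B$ and $\delta > 0$, and choose $d$ with $\nu(a, b) \leq \nu_d(a, b) + \delta$ for all tuples $b$ of contractions. By compactness, there are finitely many u.c.p.\ maps $B \to M_d$ such that every u.c.p.\ map $B \to M_d$ is within $\delta/k$ of one of them on each $a_r$. Let $\Psi$ be their direct sum.

Consider $Y = \sum_r a_r \otimes m_r$ with self-adjoint contractions $m_r \in M_m$. After changing signs, we may assume $\|Y\|$ is in the spectrum of $Y$. Take $\Lambda \colon C_0((0,1]) \otimes M_m \to B$ from Glimm's lemma, and put $b_r = \Lambda(\id \otimes m_r^{\rm T})$. In any irreducible representation of $B$, which is necessarily faithful, $\sum_r a_r \otimes b_r^{\rm op}$ is the image of $Y$ under a map that amplifies the norm one order zero map $z \mapsto \Lambda(\id \otimes z^{\rm T})^{\rm op}$. Its spectrum therefore contains that of $Y$, so $\nu(a, b) \geq \|Y\|$. On the other hand, compressing to a $d$-dimensional subspace containing the range of a witness gives $\nu_d(a,b) \leq \sup_\Phi \|(\Phi \otimes \id)(Y)\|$, where $\Phi \colon B \to M_d$ is u.c.p. By homogeneity,
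\[
	\|Y\| \leq \|(\Psi \otimes \id)(Y)\| + 2\delta \max_r \|m_r\|
\]
for all self-adjoint matrices $m_r$. Replacing $m_r$ with $m_r \otimes e_{12} + m_r^* \otimes e_{21}$ extends this to all matrices. By linear independence, $\max_r \|m_r\| \leq c\|Y\|$ for a constant $c$ depending only on $a$. As $\delta$ was arbitrary, (F3) shows that $B$ is exact, a contradiction.
\end{proof}

\subsection{A self-similar Kazhdan group}\label{sec:group}

The group $\Gamma = \mathbb Z^3 \rtimes SL_3(\mathbb Z)$ has property (T) (\cite[Chapter~1]{BHV}). Fix a finite symmetric generating set $S$ containing the identity. There is $\lambda \in (0,1)$ such that for every unitary representation $\sigma$ of $\Gamma$, the projection $E$ onto the invariant vectors satisfies
\begin{equation}\label{eq:T}
	\Big\| \Big( \frac1{|S|} \sum_{s \in S} \sigma(s) \Big)^L - E \Big\| \leq \lambda^L \quad (L \geq 1), \qquad \|\xi - E\xi\| \leq \kappa \max_{s \in S} \|\sigma(s)\xi - \xi\|,
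\end{equation}
where $\kappa = (1 - \lambda)^{-1}$.

Define $\alpha \colon \Gamma \to \Gamma$ by $\alpha(\mathbf v, g) = (2\mathbf v, g)$. The set $\Omega = \{0,1\}^3 \subseteq \mathbb Z^3$ is a transversal for $\Gamma / \alpha(\Gamma)$. For $\ell \geq 1$, let $X_\ell$ be the set of characters of $\mathbb Z^3$ of order exactly $2^\ell$. It has $n_\ell = 7 \cdot 8^{\ell - 1}$ elements. Define a representation $\pi_\ell$ of $\Gamma$ on $\ell^2(X_\ell)$ by
\[
	\pi_\ell(\mathbf v, g) \delta_\chi = (g\chi)(\mathbf v) \, \delta_{g\chi}.
\]
It is irreducible, because $\mathbb Z^3$ acts by distinct characters and $SL_3(\mathbb Z)$ is transitive on $X_\ell$. Define an isometry $W_\ell \colon \ell^2(X_\ell) \to \ell^2(X_{\ell+1})$ by $W_\ell \delta_\chi = 8^{-1/2} \sum_{\chi'^2 = \chi} \delta_{\chi'}$. A direct computation gives
\begin{equation}\label{eq:W}
	W_\ell \pi_\ell(\gamma) = \pi_{\ell+1}(\alpha(\gamma)) W_\ell, \qquad W_\ell^* \pi_{\ell+1}(\mathbf v) W_\ell = 0,
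\end{equation}
for $\gamma \in \Gamma$ and $\mathbf v \in \mathbb Z^3 \setminus 2\mathbb Z^3$.

We identify $\HS(\ell^2(X_\ell), H)$ with $H^{n_\ell}$ through $\xi \mapsto (\xi \delta_x)_{x \in X_\ell}$. The following lemma bounds the multiplicity with which $\pi_\ell$ can approximately occur in a finite von Neumann algebra. Put $\delta_1 = 1/(16\kappa^2)$.

\begin{lemma}\label{lem:dimension}
Let $M \subseteq B(H)$ be a von Neumann algebra with a faithful, normal, finite trace $\tau$, not necessarily normalized. Let $u_s \in M$, $s \in S$, be contractions. Suppose $P \in M_{n_\ell}(M)$ is a projection such that $\|u_s \xi - \xi \pi_\ell(s)\|_2 \leq \delta_1 \|\xi\|_2$ for all $s \in S$ and all $\xi$ in the range of $P$. Then $(\tau \otimes \Tr)(P) \leq 4\tau(1)/n_\ell$.
\end{lemma}

\begin{proof}
Write $n = n_\ell$ and $m = (\tau \otimes \Tr)(P)$. Let $P_x \in M_{1,n}(M)$, $x \in X_\ell$, be the rows of $P$, and concatenate them into one row $\Xi \in M_{1,n^2}(M)$. Then $\Xi^*\Xi \in M_n(M) \otimes B(\ell^2(X_\ell))$ has partial trace $\sum_x P_x^* P_x = P$ over the second factor. In this proof, norms are taken with respect to $\tau \otimes \Tr$, and $\pi(s)$ stands for $1 \otimes \pi_\ell(s)$. We have $\|\Xi\|_2^2 = m$.

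The hypothesis is an operator inequality in $M_n(M)$, and taking its trace gives $\|u_s \Xi - \Xi \pi(s)\|_2 \leq \delta_1 m^{1/2}$. Hence $\Xi^* u_s^* u_s \Xi$ is within $2\delta_1 m$ of $\pi(s)^* \Xi^* \Xi \pi(s)$ in $\|\cdot\|_1$. It is also within $2 \delta_1 m$ of $\Xi^*\Xi$, because it is dominated by $\Xi^*\Xi$ and has trace at least $(1 - \delta_1)^2 m$. By the Powers--St{\o}rmer inequality,
\[
	\big\| \pi(s)^* |\Xi| \pi(s) - |\Xi| \big\|_2 \leq 2 (\delta_1 m)^{1/2}.
\]
Since $\pi_\ell$ is irreducible, \eqref{eq:T} gives $\||\Xi| - y \otimes 1\|_2 \leq m^{1/2}/2$, where $y = (\id \otimes \tr)(|\Xi|)$. The Kadison--Schwarz inequality gives $y^2 \leq P/n$. The support projection $z$ of $|\Xi|$ is equivalent to a projection in $M$, so it has trace at most $\tau(1)$. Therefore
\[
	m^{1/2} = \big\| |\Xi| z \big\|_2 \leq (\tau(1)/n)^{1/2} + m^{1/2}/2. \qedhere
\]
\end{proof}

We also need a rigidity statement that applies to all states on an ultraproduct, not only to limits of states on the coordinates.

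\begin{lemma}\label{lem:rigid}
Let $N_i \geq 1$ be integers, write $n = n_{N_i}$, and put
\[
	\mathcal M = \prod_\U M_n \subseteq \mathcal N = \prod_\U M_n(A_i).
\]
If the centralizer of a state $\psi$ on $\mathcal N$ contains $(\pi_{N_i}(s))_i$ for all $s \in S$, then it contains $\mathcal M$, and $\psi|_{\mathcal M} = \lim_\U \tr$.
\end{lemma}

\begin{proof}
Let $\mathbb E = \tr \otimes \id$, acting coordinatewise. It suffices to prove $\psi = \psi \circ \mathbb E$. Fix $i$, write $\pi = \pi_{N_i}$, and let $y \in M_n(A_i)$ be a self-adjoint contraction with $\mathbb E(y) = 0$. For a state $\omega$ on $M_n(A_i)$, put $\Delta(\omega) = \sum_s \|\omega - \omega \circ \Ad \pi(s)\|$.

Let $\xi$ be the vector representing $\omega$ in the positive cone of the standard form of $M_n(A_i)^{**}$. The Araki--Powers--St{\o}rmer inequality (\cite[Lemma~2.10]{Haagerup75}) gives $\|\pi(s)\xi\pi(s)^* - \xi\|^2 \leq \Delta(\omega)$. By \eqref{eq:T}, $\xi$ is within $\kappa \Delta(\omega)^{1/2}$ of a vector of norm at most one that commutes with $\pi(\Gamma)$, and hence with $M_n$. The functional of this vector is invariant under $\mathbb E$, so it vanishes at $y$. Thus, for every $\epsilon > 0$,
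\[
	\omega(y) \leq 2\kappa \Delta(\omega)^{1/2} \leq \epsilon + \kappa^2 \epsilon^{-1} \Delta(\omega).
\]
By the minimax theorem, there are self-adjoint $z_s \in M_n(A_i)$ of norm at most $\kappa^2/\epsilon$ such that $y \leq 2\epsilon + \sum_s (z_s - \pi(s) z_s \pi(s)^*)$. The norm bound does not depend on $i$. It follows that $\psi(y) \leq 2\epsilon$ for every $y \in \mathcal N$ represented by such elements. Hence $\psi$ vanishes on the kernel of $\mathbb E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:wep}}\label{sec:wep}

Throughout this section, $C$ is as in \eqref{eq:two}. We first isolate the relations which will be carried from one presentation to the other. Informally, $q$ is the top level of a tower, $p$ is the sum of the lower levels, and $t$ moves each lower level to the next.

\begin{definition}
A \emph{tower} in $C$ consists of contractions $u_\gamma$ ($\gamma \in \Gamma$) and $t$, and positive contractions $p$, $q$, and $f$, such that the following hold with $\bar p = p + q$.
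\begin{itemize}
\item[(T1)] $pq = 0$, $fq = q$, and each $u_\gamma$ commutes with $p$ and $q$.
\item[(T2)] $u_\gamma^* = u_{\gamma^{-1}}$, $u_1 \bar p = \bar p$, and $u_\gamma u_{\gamma'} \bar p = u_{\gamma\gamma'} \bar p$.
\item[(T3)] $t^*t = p^2$, $\bar p t = t$, and $t u_\gamma = u_{\alpha(\gamma)} t$.
\item[(T4)] There is a non-zero row $w_1 \in M_{1,7}(C)$ with $\bar p w_1 = w_1$ and $u_\gamma w_1 = w_1 \pi_1(\gamma)$.
\end{itemize}
\end{definition}

The definition does not refer to a presentation of $C$ or to the height of the tower. The next result is the heart of the paper.

\begin{proposition}\label{prop:climb}
Suppose each $B_j$ is exact or has a faithful trace. For every tower in $C$, there is a $\V$-spatial state $\phi$ such that $\phi(f) = 1$ and the centralizer of $\phi$ contains $u_s$ for all $s \in S$.
\end{proposition}

\begin{proof}
Choose representatives in the $B_j$ for the elements of the tower. For $x \in \{\bar p, f\}$, a representation of $B_j$ on $H$, and $\xi \in \HS(\ell^2(X_\ell), H)$, put
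\[
	Q_\ell^x(\xi) = \sum_{s \in S} \|u_s \xi - \xi \pi_\ell(s)\|_2^2 + \|\xi - x\xi\|_2^2.
\]
This is the quadratic form of a positive element $\Delta_\ell^x \in M_{n_\ell}(B_j)$ of norm at most $5|S|$.

Suppose first that $\lim_\V \inf_\ell \min \operatorname{sp}(\Delta_\ell^f) = 0$. The bottom of the spectrum is attained at a pure state. So there are levels $\ell_j$, irreducible representations of the $B_j$, and unit vectors $\xi_j$ with $\lim_\V Q^f_{\ell_j}(\xi_j) = 0$. Let $\phi$ be the $\V$-spatial state given by $\rho_j = \xi_j \xi_j^*$. Then $\phi(f) = 1$. Since $u_s^* = u_{s^{-1}}$ and $S$ is symmetric,
\[
	\phi(z u_s) = \lim_\V \langle z \xi_j, \xi_j \pi_{\ell_j}(s)^* \rangle = \lim_\V \langle z\xi_j, u_s^* \xi_j \rangle = \phi(u_s z)
\]
for $z \in C$, as required. We therefore assume, towards a contradiction, that there is $\eta > 0$ such that for $\V$-many $j$,
\begin{equation}\label{eq:notop}
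	\Delta_\ell^f \geq \eta \quad \text{for all } \ell \geq 1.
\end{equation}

Put $\delta = \delta_1^2/(6|S|)$, so that $\delta \leq \delta_1$ and $(\kappa + 2)\delta \leq 1/10$. Choose $L$ with $(5|S|)^{1/2} \lambda^L < \delta/5$. Represent $B_j$ on its universal Hilbert space $H_j$. For $\xi \in \HS(\ell^2(X_\ell), H_j)$, define
\[
	Z\xi = \frac1{|S|} \sum_{s \in S} u_s \xi \pi_\ell(s)^*, \qquad J\xi = 8^{-1/2} \sum_{\mathbf v \in \Omega} u_{\mathbf v} t \xi W_\ell^* \pi_{\ell+1}(\mathbf v)^*, \qquad T_\ell = J Z^L.
\]
Then $T_\ell$ is an $n_{\ell+1} \times n_\ell$ matrix over $B_j$. We claim that for $\V$-many $j$, all $\ell$, and all unit vectors $\xi$,
\begin{equation}\label{eq:step}
	Q_\ell^{\bar p}(\xi) \leq \delta^2 \implies T_\ell \xi \neq 0 \ \text{ and } \ Q_{\ell+1}^{\bar p}(T_\ell \xi) \leq \tfrac14 \delta^2 \|T_\ell \xi\|_2^2.
\end{equation}

Otherwise, choose counterexamples $(\ell_j, \xi_j)$ for $\V$-many $j$. Let $\mathcal H$ and $\mathcal H'$ be the ultraproducts of the Hilbert spaces $\HS(\ell^2(X_\ell), H_j)$ with $\ell = \ell_j$ and $\ell = \ell_j + 1$, respectively, and let $\xi = (\xi_j) \in \mathcal H$. The algebra $C$ acts on both spaces on the left. We denote the right multiplications by $\pi(\gamma)$, $\pi'(\gamma)$, and $W^*$. On these spaces the relations of the tower hold exactly.

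By (T1) and (T2), the formula $\sigma(\gamma)\zeta = u_\gamma \zeta \pi(\gamma)^*$ defines a unitary representation of $\Gamma$ on $\mathcal K = \overline{\bar p \mathcal H}$ which commutes with $p$ and $q$. Let $E$ be the projection of $\mathcal H$ onto its invariant vectors, and let $\xi_0$ be the projection of $\xi$ onto $\mathcal K$. Then $\|\xi - \xi_0\| \leq \|\xi - \bar p \xi\| \leq \delta$ and $\|\sigma(s)\xi_0 - \xi_0\| \leq \delta$ for $s \in S$. So \eqref{eq:T} gives
\[
	\|\bar p E\xi\| \geq \|E\xi\| - \delta \geq 1 - (\kappa + 2)\delta \geq 9/10.
\]
The vector $qE\xi$ is $\sigma$-invariant and is fixed by $f$, so it is zero by \eqref{eq:notop}. Thus $\|pE\xi\| \geq 9/10$.

By \eqref{eq:W}, the summands defining $J\zeta$ are mutually orthogonal. By (T3), $t\zeta \in \mathcal K$, and so $\|J\zeta\| = \|t\zeta\| = \|p\zeta\|$ for $\zeta \in \mathcal H$. In particular, $J$ is a contraction that vanishes on $\mathcal K^\perp$. Put $\zeta = E\xi$ and $T\xi = JZ^L\xi = JZ^L\xi_0$. Then
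\begin{equation}\label{eq:near}
	\|J\zeta\| \geq 9/10 \qquad \text{and} \qquad \|T\xi - J\zeta\| \leq \lambda^L.
\end{equation}
Given $\gamma \in \Gamma$ and $\mathbf v \in \Omega$, write $\gamma \mathbf v = \mathbf v' \alpha(\gamma')$ with $\mathbf v' \in \Omega$. Using (T2), (T3), \eqref{eq:W}, and the invariance of $\zeta$, we get
\[
	u_\gamma u_{\mathbf v} t \zeta W^* \pi'(\mathbf v)^* \pi'(\gamma)^* = u_{\mathbf v'} t \big( u_{\gamma'} \zeta \pi(\gamma')^* \big) W^* \pi'(\mathbf v')^* = u_{\mathbf v'} t \zeta W^* \pi'(\mathbf v')^*.
\]
As $\mathbf v \mapsto \mathbf v'$ permutes $\Omega$, it follows that $u_\gamma (J\zeta) = (J\zeta) \pi'(\gamma)$. Also $\bar p J\zeta = J\zeta$. So the limit of the forms $Q^{\bar p}_{\ell_j + 1}$ vanishes at $J\zeta$. By \eqref{eq:near}, its value at $T\xi$ is less than $(\delta/5)^2$, while $\|T\xi\| > 4/5$. This contradicts the choice of the $\xi_j$ and proves the claim.

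By (T4), $\Delta_1^{\bar p}$ is not invertible in $M_7(C)$. We may therefore fix one index $j$ for which \eqref{eq:step} holds and $\min \operatorname{sp}(\Delta_1^{\bar p}) < \delta^2$. Let $P_\ell \in M_{n_\ell}(B_j^{**})$ be the spectral projection of $\Delta_\ell^{\bar p}$ for $[0, \delta^2]$. If $\xi$ is a unit vector in the range of $P_\ell$, then \eqref{eq:step} gives $\|(1 - P_{\ell+1}) T_\ell \xi\|_2 \leq \frac12 \|T_\ell \xi\|_2$, and so $P_{\ell+1} T_\ell \xi \neq 0$. Hence
\begin{equation}\label{eq:chain}
	P_1 \precsim P_2 \precsim P_3 \precsim \cdots
\end{equation}
in the sense of Murray and von Neumann. Moreover, $P_1$ dominates a non-zero positive element of $M_7(B_j)$.

If $B_j$ has a faithful trace $\tau$, then \eqref{eq:chain} and Lemma~\ref{lem:dimension}, applied in the GNS representation, give $0 < (\tau \otimes \Tr)(P_1) \leq 4/n_\ell$ for every $\ell$. This is impossible.

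If $B_j$ is exact, take $\Phi \colon B_j \to M_d$ from (F3) for the span of $1$, the $u_s$, and the $u_s^*$, with tolerance $\delta$. Fix $\ell$. Since $P_\ell \neq 0$, the positive element $Y = |S| + \re \sum_s u_s \otimes \overline{\pi_\ell(s)}$ has norm at least $|S|(2 - \delta)$. So $\|(\Phi \otimes \id)(Y)\| \geq |S|(2 - 3\delta)$. This gives a unit vector $\zeta \in \HS(\ell^2(X_\ell), \mathbb C^d)$ with
\[
	\|\Phi(u_s) \zeta - \zeta \pi_\ell(s)\|_2^2 \leq 6|S|\delta = \delta_1^2, \qquad s \in S.
\]
Apply Lemma~\ref{lem:dimension} to $(M_d, \Tr)$ and the projection onto $\mathbb C\zeta$. We obtain $n_\ell \leq 4d$ for every $\ell$, which is again impossible.
\end{proof}

Next we build towers from the other presentation. For integers $N = N_i \geq 1$, write $n = n_N$, and let $D = 8^N - 1$ be the dimension of $\bigoplus_{\ell \leq N} \ell^2(X_\ell)$.

\begin{lemma}\label{lem:build}
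Suppose that for each $i$, the elements $e \in A_i$ and $R_0 \in M_{1,D}(A_i)$ satisfy the conclusion of Lemma~\ref{lem:excision} for an isometry $V$, with $F = \{1\}$ and $\epsilon = \epsilon_i$. Then there are a tower in $C$, a contraction $w \in \prod_\U M_{1,n}(A_i)$, and a positive contraction $h \in C$ represented by elements of $C^*(e)$, such that
\begin{equation}\label{eq:w}
	f = ww^*, \qquad u_\gamma w = w \pi_N(\gamma), \qquad w(1 \otimes h) = w.
\end{equation}
\end{lemma}

\begin{proof}
Choose positive elements $h_0, \ldots, h_{N+2} \in C^*(e)$ of norm one with $h_{\ell+1} h_\ell = h_\ell$. By \eqref{eq:excision}, the maps $\Theta(y) = R_0 y R_0^*$ induce an isometric $^*$-homomorphism $\prod_\U M_D(C^*(e)) \to C$. Likewise, $\Theta(y) R_0 z = R_0 y z$ and $\|R_0 z\| = \|z\|$ in the ultraproduct, for bounded families $z$ of rectangular matrices over $C^*(e)$. Let $\iota_\ell$ be the inclusion of $\ell^2(X_\ell)$ into $\mathbb C^D$, and let $1_\ell = \iota_\ell \iota_\ell^*$. Put $h = h_{N+2}$ and
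\begin{gather*}
	u_\gamma = \Theta\Big( \bigoplus_{\ell \leq N} \pi_\ell(\gamma) \otimes h \Big), \qquad t = \Theta\Big( \sum_{\ell < N} \iota_{\ell+1} W_\ell \iota_\ell^* \otimes h_\ell \Big), \\
	p = \Theta\Big( \sum_{\ell < N} 1_\ell \otimes h_\ell \Big), \qquad q = \Theta(1_N \otimes h_N), \\
	w = R_0(\iota_N \otimes h_{N+1}), \qquad w_1 = R_0(\iota_1 \otimes h_0), \qquad f = ww^*.
\end{gather*}
Relations (T1)--(T4) and \eqref{eq:w} follow from \eqref{eq:W} and the identities $h_m h_\ell = h_\ell$ for $m > \ell$.
\end{proof}

Suppose now that we have a tower as in Lemma~\ref{lem:build} and a state $\phi = \lim_\V \Tr(\rho_j \, \cdot \,)$ as in Proposition~\ref{prop:climb}. With $\mathcal M \subseteq \mathcal N$ as in Lemma~\ref{lem:rigid}, define a state on $\mathcal N$ by
\begin{equation}
	\psi(y) = \phi(w y w^*).
\end{equation}
For $v, a \in C$ and $x \in \mathcal M$, say that $v$ \emph{compresses $a$ to $x$} if there is a positive contraction $c \in C$ such that
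\begin{equation}\label{eq:compress}
	\psi(1 \otimes c) = 1 \qquad \text{and} \qquad v^* a v = w (x \otimes c) w^*.
\end{equation}
The following lemma converts matrices on the $\U$-side into finite rank witnesses on the $\V$-side. We write $\tr$ also for the limit trace on $\mathcal M$.

\begin{lemma}\label{lem:test}
Let $a$ and $b$ be $k$-tuples in $C$, and put $a_0 = b_0 = 1$. Suppose that for $0 \leq r \leq k$, the element $v$ compresses $a_r$ to $x_r$ and the element $v'$ compresses $b_r$ to $y_r$. If $\tr(x_0 y_0) > 0$, then
\[
	\lim_\V \nu_{\rank \rho_j}(a, b) \geq \frac{\re \sum_{r=1}^k \tr(x_r y_r)}{\tr(x_0 y_0)}.
\]
\end{lemma}

\begin{proof}
If a state takes the value $1$ at a positive contraction, then that contraction can be inserted or removed at either end of any argument of the state. We use this for $\phi$ with $ww^*$, and for $\psi$ with $w^*w$ and $1 \otimes c$.

By \eqref{eq:w} and (T2), $w\pi_N(s) = u_s w$ and $\pi_N(s) w^* = w^* u_s$. So the centralizer of $\psi$ contains each $\pi_N(s)$. By Lemma~\ref{lem:rigid}, it contains $\mathcal M$, and $\psi|_{\mathcal M} = \tr$. Fix $r$, and write $X = v^* a_r v = w(x_r \otimes c)w^*$ and $Y = v'^* b_r v' = w(y_r \otimes c')w^*$. For $z \in C$,
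\[
	\phi(Yz) = \psi((y_r \otimes 1) w^* z w) = \psi(w^* z w (y_r \otimes 1)) = \phi(zY),
\]
so $Y$ is in the centralizer of $\phi$. Similarly,
\[
	\phi(XY) = \psi((x_r \otimes 1) w^* w (y_r \otimes 1)) = \psi((y_r x_r \otimes 1) w^* w) = \tr(x_r y_r).
\]
On $H_j$, define $\zeta_j = v \rho_j^{1/2} v'^*$, which has rank at most $\rank \rho_j$. By Lemma~\ref{lem:ps},
\[
	\lim_\V \Tr(\zeta_j^* a_r \zeta_j b_r) = \lim_\V \Tr(\rho_j^{1/2} X \rho_j^{1/2} Y) = \phi(XY) = \tr(x_r y_r).
\]
The case $r = 0$ computes $\lim_\V \|\zeta_j\|_2^2$, and the result follows on normalizing $\zeta_j$.
\end{proof}

\begin{proposition}\label{prop:key}
If each $B_j$ is exact or has a faithful trace, then $\lim_\U \nu(a, b) \leq \lim_\V \nu(a, b)$ for all $k$-tuples $a$ and $b$ in $C$.
\end{proposition}

\begin{proof}
We may assume all entries are contractions. Fix $\epsilon > 0$, and take $\theta$ from Lemma~\ref{lem:flat}. For each $i$, choose an irreducible representation of $A_i$ on a Hilbert space $H$ and an operator $\xi$ on $H$, of finite rank $d \geq 1$ and with non-zero singular values in $[\theta, 1]$, such that
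\begin{equation}\label{eq:witness}
	\beta(a, b; \xi) \geq (\nu(a, b) - 2\epsilon) \|\xi\|_2^2.
\end{equation}
Let $N = N_i$ be least with $n = n_N \geq d$. Then $n \leq 8d$ and $D \leq 10d$.

Replace $A_i$, $B_j$, and $C$ by their $10 \times 10$ matrix algebras, with $a$ and $b$ embedded diagonally, and replace $H$ by $H^{10}$, with $\xi$ on the first summand. This does not affect the hypothesis, the values of $\nu$, or \eqref{eq:witness}. There is now an isometry $V_0 \colon \mathbb C^D \to H$. There are also contractions $V_1, V_2 \colon \mathbb C^n \to H$ with $\xi = V_1 V_2^*$.

Apply Lemma~\ref{lem:excision} to $V = (V_0, V_1, V_2)$, with $F = \{1, a_1, \ldots, a_k, b_1, \ldots, b_k\}$ and tolerance $\epsilon_i$. This gives $e$ and $R = (R_0, R_1, R_2)$. Lemma~\ref{lem:build}, applied to $e$ and $R_0$, gives a tower together with $w$ and $h$. Proposition~\ref{prop:climb} then gives $\phi$. Define elements of $C$ by
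\[
	v = R_1 (1 \otimes h) w^* \qquad \text{and} \qquad v' = R_2 (1 \otimes h) w^*.
\]
By \eqref{eq:w}, $\psi(1 \otimes h^2) = \phi(f) = 1$. So by \eqref{eq:excision}, and with $a_0 = b_0 = 1$, the element $v$ compresses $a_r$ to $x_r = V_1^* a_r V_1$, and $v'$ compresses $b_r$ to $y_r = V_2^* b_r V_2$. In each coordinate, $\Tr(x_r y_r) = \Tr(\xi^* a_r \xi b_r)$. In particular,
\[
	\tr(x_0 y_0) = \lim_\U \|\xi\|_2^2 / n \geq \theta^2/8.
\]
Lemma~\ref{lem:test} and \eqref{eq:witness} give $\lim_\V \nu(a, b) \geq \lim_\U \nu(a, b) - 2\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wep}]
Choose presentations \eqref{eq:two} in which each $A_i$ has the WEP and each $B_j$ equals $B$. The hypotheses pass to matrix algebras. By (F2), it therefore suffices to prove $\|a\|_{\max} \leq \|a\|_{\min}$ for a tuple $a$ in $B$, where the norms are computed in $B$. View $a$ as a tuple in $C$, with representatives $a^{(i)}$ in the $A_i$.

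Nearly optimal factorizations of the $a^{(i)}$, as in (F1), assemble to a factorization of $a$ in $C$. On the $\V$-side, this gives factorizations of tuples in $B$ converging to $a$ along $\V$. Hence
\[
	\|a\|_{\max} \leq \lim_\U \|a^{(i)}\|_{\max} = \lim_\U \|a^{(i)}\|_{\min}.
\]
By Lemma~\ref{lem:min}, there is a tuple $b$ of contractions in $M_2(C)$ with $\lim_\U \|a^{(i)}\|_{\min} = 2\lim_\U \nu(\tilde a, b)$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:min} again, this is at most $2 \lim_\V \nu(\tilde a, b) \leq \|a\|_{\min}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact}}

In Proposition~\ref{prop:key}, the tower was chosen after both tuples $a$ and $b$. To prove exactness, we need a bound on the rank of the witness that does not depend on $b$. We will therefore fix the tower and the state first, and use simplicity to attach witnesses to them afterwards.

We may assume $B$ is infinite-dimensional. Choose presentations \eqref{eq:two} in which each $A_i$ is exact and each $B_j$ equals $B$. Note that the trace on $B$ is faithful, and that no irreducible representation of $B$ contains a non-zero compact operator.

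\begin{lemma}\label{lem:room}
For $\U$-many $i$, every non-zero hereditary subalgebra of $A_i$ has irreducible representations of arbitrarily large dimension.
\end{lemma}

\begin{proof}
Otherwise, for $\U$-many $i$, the algebra $A_i$ has a non-zero hereditary subalgebra of type I, and hence a non-zero commutative one (\cite[Section~6.1]{Pedersen}). So there is a positive $e \in C$ of norm one with $eCe$ commutative. On the $\V$-side, Glimm's lemma gives square-zero elements of norm one in the hereditary subalgebras of $B$ generated by the representatives of $(2e - 1)_+$. These have the form $e y_j e$ with $\|y_j\| \leq 4$. They define a non-zero nilpotent in $eCe$, a contradiction.
\end{proof}

We discard the remaining indices $i$. For any choice of $N_i$, Lemmas~\ref{lem:excision} and~\ref{lem:build} now give a tower and a row $w$ of length $n = n_{N_i}$, and Proposition~\ref{prop:climb} gives a state $\phi$. The next lemma refers to such a choice.

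\begin{lemma}\label{lem:attach}
Let $F \subseteq C$ be a finite set containing $1$. For each $i$, let $A_i$ act irreducibly on a Hilbert space $H$, and let $V \colon \mathbb C^d \to H$ be a contraction, where $1 \leq d \leq n$. Put $m = \lfloor n/d \rfloor$. Then there is $v \in C$ which compresses each $a \in F$ to $(V^* a V \otimes 1_m) \oplus 0_{n - dm} \in \mathcal M$.
\end{lemma}

\begin{proof}
For each $i$, apply Lemma~\ref{lem:excision} to $V$ and $F$ with tolerance $\epsilon_i$, obtaining $e$ and $R$. By Lemma~\ref{lem:room} and Glimm's lemma, $\overline{eA_ie}$ contains a positive element $g$ of norm one and elements $g_{\mu, x}$, for $1 \leq \mu \leq m$ and $1 \leq x \leq n$, such that
\[
	g_{\mu, x}^* \, g_{\mu', x'} = \delta_{\mu\mu'} \delta_{xx'} \, g.
\]

Consider $g \in C$ on the $\V$-side. For $\V$-many $j$, its representative $g_j$ is non-zero. The spectral subspace of $g_j$ in $H_j$ for $(\|g_j\| - \epsilon_j, \infty)$ is then infinite-dimensional, so some partial isometry maps the range of $\rho_j$ isometrically into it. Approximating these partial isometries by Kaplansky's density theorem, we obtain a contraction $z \in C$ with $\phi(z^* g z) = 1$.

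Return to the $\U$-side. Let $w_x$ be the entries of $w$, and put
\[
	y = w^* z^* g z w \in M_n(A_i), \qquad y_0 = \sum_x y_{xx} \in A_i, \qquad \eta = \epsilon_i / n.
\]
Define $c = y_0 (y_0 + \eta)^{-1}$, and let $G \in M_{1,m}(A_i)$ be the row with entries
\[
	G_\mu = \sum_x g_{\mu, x} z w_x (y_0 + \eta)^{-1/2}.
\]
Then $G^*G = 1_m \otimes c$, so $G$ is a contraction, and its entries lie in $\overline{eA_i}$. Since $y \geq 0$, we have $y \leq n (1 \otimes y_0)$. Also $n y_0 (1 - c) \leq n\eta = \epsilon_i$. It follows that $y (1 \otimes (1 - c)) = 0$ in $\mathcal N$. But $y$ is a positive contraction in $\mathcal N$ with $\psi(y) = \phi(z^* g z) = 1$. Therefore $\psi(1 \otimes c) = 1$.

Finally, extend the row $R(1_d \otimes G)$ by zeros to a row $R'$ of length $n$, and put $v = R' w^*$. Then \eqref{eq:excision} gives the second identity in \eqref{eq:compress}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
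Suppose $B$ is not exact. Take a $k$-tuple $a$ in $B$ and $\delta > 0$ from Lemma~\ref{lem:rank}(2). Put $\epsilon = \delta/3$, and take $\theta$ from Lemma~\ref{lem:flat}. View $a$ as a tuple in $C$. For each $i$, choose $N_i$ so that $n = n_{N_i}$ is at least the integer given by Lemma~\ref{lem:rank}(1) for $\epsilon$ and the representative of $a$ in $A_i$. Fix a tower for these $N_i$, and a state $\phi = \lim_\V \Tr(\rho_j \, \cdot \,)$, as above.

By the choice of $a$ and $\delta$, there is a $k$-tuple $b$ of contractions in $C$ with
\begin{equation}\label{eq:gap}
	\lim_\V \nu(a, b) \geq \lim_\V \nu_{\rank \rho_j}(a, b) + \delta.
\end{equation}
Since the $A_i$ are exact, Proposition~\ref{prop:key} applies with the two presentations interchanged, and gives
\begin{equation}\label{eq:back}
	\lim_\U \nu(a, b) \geq \lim_\V \nu(a, b).
\end{equation}

By Lemmas~\ref{lem:rank}(1) and~\ref{lem:flat}, for each $i$ there are irreducible representations $\pi, \pi'$ of $A_i$ and an operator $\xi \colon H_{\pi'} \to H_\pi$, of rank $d$ with $1 \leq d \leq n$ and with non-zero singular values in $[\theta, 1]$, such that
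\[
	\beta(\pi(a), \pi'(b); \xi) \geq (\nu(a, b) - 2\epsilon) \|\xi\|_2^2.
\]
Write $\xi = V_1 V_2^*$ for contractions $V_1 \colon \mathbb C^d \to H_\pi$ and $V_2 \colon \mathbb C^d \to H_{\pi'}$, and put $m = \lfloor n/d \rfloor$ and $a_0 = b_0 = 1$. Two applications of Lemma~\ref{lem:attach} give $v, v' \in C$ which compress $a_r$ and $b_r$, respectively, to
\[
	x_r = (V_1^* \pi(a_r) V_1 \otimes 1_m) \oplus 0 \qquad \text{and} \qquad y_r = (V_2^* \pi'(b_r) V_2 \otimes 1_m) \oplus 0.
\]
In each coordinate, $\Tr(x_r y_r) = m \Tr(\xi^* \pi(a_r) \xi \pi'(b_r))$. Since $dm \geq n/2$, we have $\tr(x_0 y_0) \geq \theta^2/2$. Lemma~\ref{lem:test} now gives
\[
	\lim_\V \nu_{\rank \rho_j}(a, b) \geq \lim_\U \nu(a, b) - 2\epsilon.
\]
Together with \eqref{eq:gap} and \eqref{eq:back}, this yields $\delta \leq 2\epsilon$, a contradiction.
\end{proof}

\section{Proofs of Theorem~\ref{thm:nuclear} and the corollaries}

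\begin{proof}[Proof of Theorem~\ref{thm:nuclear}]
Suppose, more generally, that $B$ is elementarily equivalent to an ultraproduct of nuclear $C^*$-algebras. These algebras are exact and have the WEP. If $B$ is simple and has a trace, then $B$ is exact by Theorem~\ref{thm:exact}. So $B$ is exact in either case. By Theorem~\ref{thm:wep}, $B$ has the WEP, and it is nuclear by (F4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
Being unital is an elementary property, as is being simple and purely infinite. Among separable $C^*$-algebras, so is absorbing $\mathcal O_2$ or $\mathcal Z$ tensorially (\cite[Section~2.5]{FHLRTVW}).

In (1), $B$ is nuclear by Theorem~\ref{thm:nuclear}. It is also unital, simple, and $\mathcal O_2$-stable, so $B \cong B \otimes \mathcal O_2 \cong \mathcal O_2$ by Kirchberg's absorption theorem (\cite{KirchbergPhillips}).

For (2), let $C$ be a common ultrapower of $B$ and $\mathcal Z$. Then $C$ has a unique trace (\cite{Ozawa}). It restricts to $B$, and every trace on $B$ extends to $C$, so $B$ has a unique trace. Hence $B$ is nuclear by Theorem~\ref{thm:nuclear}.

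The algebra $\mathcal Z$ has $K$-theory $(\mathbb Z[1], 0)$, stable rank one, and strict comparison (\cite{JiangSu, Rordam}). So every projection in $M_m(\mathcal Z)$ is equivalent to $1^{\oplus r}$ for some $r \leq m$. This passes to $C$ and then to $B$, and thus $K_0(B) = \mathbb Z[1_B]$. By \cite[Theorem~1.2]{KES}, for every unitary $u \in M_m(\mathcal Z)$, the unitary $u \oplus 1$ is a norm limit of products $e^{ih} e^{ik}$, with $h, k \in M_{2m}(\mathcal Z)$ self-adjoint and of norm at most $\pi$. Because of the norm bound, this also passes to $C$ and then to $B$, and thus $K_1(B) = 0$. So $B$ is a unital, separable, simple, nuclear, $\mathcal Z$-stable $C^*$-algebra with the same $K$-theory and traces as $\mathcal Z$. If $B$ satisfies the universal coefficient theorem, then $B \cong \mathcal Z$ by the classification theorem (see \cite{CGSTW}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
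A reduced group $C^*$-algebra has a faithful trace, and it has the WEP if and only if the group is amenable (see \cite[Section~3.6]{BrownOzawa}). So the first statement follows from Theorem~\ref{thm:wep}. The second is a special case of Theorem~\ref{thm:exact}.

Now let $G$ be a non-abelian free group. It is exact, so it remains to show that $B = C^*_r(H)$ is simple. By Powers' averaging argument (\cite{Powers}), for each $\epsilon > 0$ there is $m$ such that every self-adjoint contraction in $C^*_r(G)$ has an average of $m$ unitary conjugates within $\epsilon$ of a scalar. This property passes to a common ultrapower, and then to $B$. If $a \in B$ is non-zero and positive, then its canonical trace is positive, so some average of unitary conjugates of $a$ is invertible. Hence $B$ is simple.
\end{proof}

\end{document}
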